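\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tK}{\widetilde{K}}

\title{Distribution of Rational Subspaces and Their Two Shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

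\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q$ be a positive definite quadratic form on $V=\bQ^n$ with an integral Gram matrix of determinant $\Delta$, and write $\Lambda=\bZ^n$. A subspace $L\subset V$ of dimension $k$ and codimension $m=n-k$ determines the two lattices
\[
M_L=L\cap\Lambda\quad\text{and}\quad N_L=L^\perp\cap\Lambda .
\]
We denote by $\cH_D$ the finite set of $k$-dimensional subspaces for which the Gram matrix of $M_L$ has determinant $D$. For $k=1$, the distribution of $\cH_D$ in the real Grassmannian $\Gr_{n,k}$ is the subject of Linnik's problem.

The \emph{shape} $[M]$ of a euclidean lattice $M$ of rank $k$ is its class up to isometry and scaling. The space $\cS_k$ of shapes is a quotient of $\SL_k(\bZ)\backslash\SL_k(\bR)$, from which it inherits a metric and a probability measure. We study the triples
\begin{equation}\label{triples}
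\bigl(L,[M_L],[N_L]\bigr)\in\Gr_{n,k}\times\cS_k\times\cS_m,\qquad L\in\cH_D .
\end{equation}
On average over $D$ this problem goes back to Maass \cite{Maass} and Schmidt \cite{Schmidt}, and was solved by Horesh and Karasik \cite{HK}. For a single $D$ and $k=1$, Aka, Einsiedler and Shapira \cite{AES} proved equidistribution for $n\geq4$, with a congruence condition on $D$ if $n=4,5$. Einsiedler, R\"uhr and Wirth \cite{ERW} removed that condition and obtained a polynomial rate in these two dimensions.

Aka, Musso and Wieser conjectured \cite[Conj.~1.1]{AMW} that for every $Q$ and all $k,m\geq2$ the triples \eqref{triples} equidistribute as $D\to\infty$ with $\cH_D\neq\emptyset$. They proved the following \cite[Thm.~1.4]{AMW}.

\begin{theorem}[AMW]\label{thm:AMW}
Let $2\leq k\leq m$ with $m\geq4$, and fix an odd prime $p\nmid\Delta$. The triples \eqref{triples} equidistribute along any sequence of $D$ with $\cH_D\ne\emptyset$ such that
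\begin{itemize}
\item the $k$-th power free part of $D$ tends to infinity,
\item $p\nmid D$ if $k\in\{3,4\}$, and $-D$ is a non-zero square modulo $p$ if $k=2$.
\end{itemize}
\end{theorem}

We settle the conjecture for all $n\geq5$. Put $D_*=D$ if $k,m\geq3$, if $Q$ is the sum of $n$ squares, or if $D$ is square free. In the remaining cases put $D_*=D/p^2$, where $p$ is the largest prime whose square divides $D$. For a bounded Lipschitz function, $\|\cdot\|$ is the sum of its supremum norm and its Lipschitz constant.

\begin{theorem}\label{thm:main}
Let $n\geq5$ and $2\leq k\leq n-2$. There exists $\kappa>0$, depending only on $n$, such that whenever $\cH_D\neq\emptyset$,
\[
\Bigl|\frac1{|\cH_D|}\sum_{L\in\cH_D}\psi(L)\varphi_1([M_L])\varphi_2([N_L])-\int\psi\int\varphi_1\int\varphi_2\Bigr|
\ll D_*^{-\kappa}\,\|\psi\|\|\varphi_1\|\|\varphi_2\|
\]
for all bounded Lipschitz functions $\psi,\varphi_1,\varphi_2$ on $\Gr_{n,k}$, $\cS_k$ and $\cS_m$.
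\end{theorem}

One cannot replace $D_*$ by $D$ in general, contrary to the expectation in \cite[Rem.~1.8]{AMW}.

\begin{proposition}\label{prop:counter}
Let $n\geq5$, $k=2$ and $Q=3x_1^2+3x_2^2+8(x_3^2+\dots+x_n^2)$. For every large prime $p\equiv3\pmod4$ the set $\cH_{p^2}$ is non-empty, and $M_L$ is a square lattice for all $L\in\cH_{p^2}$.
\end{proposition}

\begin{corollary}
Let $n\geq5$. The conjecture of Aka, Musso and Wieser is true for every $Q$ if $k,m\geq3$, and for every $k$ if $Q$ is the sum of squares. It is false for $k=2$ and suitable $Q$. Any sequence along which it fails has a subsequence of the form $D_0p^2$ with $D_0$ fixed and $p$ prime.
\end{corollary}

Our proof also allows us to fix the isometry class of $M_L$, a problem raised in \cite[\S1.2]{AMW}. Let $q$ be a positive definite integral symmetric $k\times k$ matrix, and let $\min(q)$ be its least value on $\bZ^k\setminus\{0\}$. Let $\mathcal R_q$ be the set of isometric embeddings $\iota:(\bZ^k,q)\to\Lambda$ with primitive image. Each $\iota$ gives a point $\iota q^{-1/2}$ in the manifold of orthonormal $k$-frames, and an orthogonal lattice $N_\iota$.

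\begin{theorem}\label{thm:fixed}
Let $1\leq k<m$ and $m\geq3$. There exists $\kappa>0$, depending only on $n$, such that whenever $\mathcal R_q\neq\emptyset$,
\[
\Bigl|\frac1{|\mathcal R_q|}\sum_{\iota\in\mathcal R_q}\psi(\iota q^{-1/2})\varphi([N_\iota])-\int\psi\int\varphi\Bigr|\ll\min(q)^{-\kappa}\|\psi\|\|\varphi\|
\]
for all bounded Lipschitz functions $\psi$ on the manifold of frames and $\varphi$ on $\cS_m$.
\end{theorem}

This would be false for $k=m$. If $Q$ is the sum of eight squares and $q=cI_4$, then $N_\iota$ is always isometric to $cI_4$.

Throughout, test functions are real valued and implicit constants may depend on $Q$. The letters $A$ and $\kappa$ denote a large and a small positive exponent. They depend only on $n$ and may change from line to line. If $\min(k,m)=2$, the constant in Theorem~\ref{thm:main} is ineffective because we use Siegel's bound for class numbers. We do not treat $n=4$, where the stabilizer of $L$ is a torus (see \cite{AEW}), nor the refinement to basis extensions in \cite[\S1.1]{AMW}. An effective version of the conjecture for $k\neq2$, by Aka, Einsiedler, Luethi, Michel and Wieser, was announced in \cite[Rem.~1.7]{AMW}. To our knowledge it has not appeared.

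\subsection{Shearing at a Varying Prime}

The congruence conditions in Theorem~\ref{thm:AMW} make the stabilizer of $L$ isotropic at a fixed prime. We use instead the strategy of \cite{ERW}. One works at a prime of logarithmic size that depends on $D$. Effective equidistribution on one factor gives two nearby generic points whose displacement in that factor is not too small, and shearing them apart gives almost invariance in a new direction. Shearing is due to Ratner \cite{Ratner}, and its effective form comes from \cite{EMV,EMMV}.

In \cite{ERW} the new direction may lie in either factor, and the argument is iterated through an explicit list of Lie algebras. For $k\geq2$ the group $\SO(L^\perp)$ has a centralizer of positive dimension, and the intermediate Lie algebras come in continuous families. We replace the iteration by a count. Elements of norm $T$ in $\SO(L^\perp)$ stretch the $km$ directions of the Grassmannian by at most $T$, whereas they stretch the $\frac12(m^2+m-2)$ directions of $\cS_m$ by up to $T^2$. For $k\leq m$ and $m\geq 3$ we have $m^2+m-2>km$. So the two points can be chosen to separate in the second factor while they stay together in the first, and then one shear suffices. The count is similar in spirit to the slow entropy of unipotent flows \cite{KVW}.

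For the single factors we rely on \cite{EMMV}, on the preprint \cite{ELMW} of Einsiedler, Lindenstrauss, Mohammadi and Wieser, and on Duke's theorem \cite{Duke}. As in \cite{AMW}, the shape of $M_L$ can be added at the end because $\SO(L^\perp)$ does not move it. The hypothesis on power free parts is removed in Section~\ref{sec:forms}, where $D_*$ arises from Hilbert reciprocity.

\section{Reformulation in Terms of Adelic Orbits}\label{sec:reform}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:fixed} from three statements that are proved later. We fix $L\in\cH_D$ and write $M=M_L$ and $N=N_L$.

\subsection{Determinant and content}

The \emph{content} $c(M)$ of an integral lattice $M$ of rank $k$ is the greatest common divisor of the entries of its Gram matrix. We put
\[
R(M)=\det(M)/c(M)^k .
\]
This depends only on the genus of $M$. The dual lattice is denoted by $M^\#$.

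\begin{lemma}\label{lem:content}
We have $\det N\mid\Delta D$ and $D\mid\Delta\det N$. If $k<m$ then $R(N)\gg D$, and if $k=m$ then $R(N)\gg R(M)$.
\end{lemma}

\begin{proof}
The orthogonal projections embed $\Lambda/(M\oplus N)$ in $M^\#/M$ and in $N^\#/N$. They map $\Lambda^\#$ onto $M^\#$ and $N^\#$, so both indices divide $\Delta$. This gives the first claim.

Let $c=c(N)$. The $c$-torsion of $N^\#/N$ has order $c^m$, so that of $M^\#/M$ has order at least $c^m/\Delta$. But $M^\#/M$ is a product of $k$ cyclic groups, one of which has order $c(M)$. Hence $c^m\leq\Delta c^{k-1}\gcd(c,c(M))$. It follows that $c\leq\Delta$ if $k<m$, and that $c\leq\Delta c(M)$ if $k=m$.
\end{proof}

\subsection{The two ambient spaces}

For a $\bQ$-group $\bG$ we write $[\bG]=\bG(\bQ)\backslash\bG(\bA)$, and we integrate with respect to the invariant probability measure. If $g$ is an adelic linear map, $g\Lambda$ is the lattice with completions $g_p\Lambda_p$. Put
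\[
\bG=\SO(V),\qquad\bG'=\SL(L^\perp),\qquad X=[\bG],\qquad Z=[\bG'].
\]
Let $K=\prod K_p<\bG(\bA_f)$ and $K'=\prod K'_p<\bG'(\bA_f)$ be the stabilizers of $\Lambda$ and $N$.

The euclidean structure defines left-invariant Riemannian metrics on $\bG(\bR)$ and $\bG'(\bR)$, the first of which is bi-invariant. A function on $X$ or $Z$ has \emph{level} $\mathfrak n$ if it is invariant under the principal congruence subgroup modulo $\mathfrak n$ of $K$ or $K'$. Its norm $\|\cdot\|$ is its supremum plus its Lipschitz constant along the orbits of the real group. Sending $g\in\bG'(\bA)$ to the shape of $g_\infty^{-1}(gN)$ defines a measure preserving map $Z\to\cS_m$. Thus functions on $\cS_m$ are functions of level $1$ on $Z$.

\subsection{The orbits of the two orthogonal groups}

Let $\bH_1=\SO(L)$ and $\bH_2=\SO(L^\perp)$, which are commuting subgroups of $\bG$. Our main dynamical result is the following.

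\begin{theorem}\label{thm:orbit}
Let $1\leq k\leq m$ and $m\geq3$. For $f$ of level $1$ on $X$ and $\varphi$ on $\cS_m$,
\[
\Bigl|\int_{[\bH_2]}f(h)\varphi([hN])\,dh-\int f\int\varphi\Bigr|\ll\bigl(\min(M)^{-\kappa}+(\log2D)^AR(N)^{-\kappa}\bigr)\|f\|\|\varphi\|.
\]
\end{theorem}

The genus of $\Lambda$ has finitely many classes. Hence any estimate of this kind holds uniformly for the lattices $h\Lambda$ with $h\in\bG(\bA)$. The function $f(\cdot\,h)$ has level $1$ with respect to $h\Lambda$, and has the same norm as $f$.

The next statement is known, see Section~\ref{sec:single} and Appendix~\ref{app:duke}.

\begin{proposition}\label{prop:genus}
For every positive definite integral lattice $M$ of rank $k\geq2$,
\[
\Bigl|\int_{[\SO(M)]}\varphi([hM])\,dh-\int\varphi\Bigr|\ll R(M)^{-\kappa}\|\varphi\|.
\]
\end{proposition}

Finally, in Section~\ref{sec:forms} we show that $R(M_L)$ is rarely small.

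\begin{proposition}\label{prop:rare}
Let $2\leq k\leq m$, $m\geq3$ and $\delta=1/(10k^2)$. The number of $L\in\cH_D$ with $R(M_L)\leq D_*^{\delta}$ is $\ll D_*^{-1/5}|\cH_D|$.
\end{proposition}

\subsection{Packets}

Let $x$ be either a generator of $\bigwedge^kM$, or an element of $\mathcal R_q$ with image $M$. Its stabilizer $\bH$ in $\bG$ is $\bH_1\times\bH_2$ in the first case and $\bH_2$ in the second. The \emph{packet} $P$ of $x$ consists of all $x'\in\bG(\bQ)x$ that lie in $K_px$ for every $p$. The packets partition the set of oriented subspaces in $\cH_D$, respectively the set $\mathcal R_q$. The numbers $R(M)$ and $R(N)$ are constant on each packet.

We regard $\psi$ as a function on $\bG(\bR)x$ and define
\[
f(g)=\sum_{\gamma\in\bG(\bQ)}\psi(\gamma g_\infty x)\,1_K(\gamma g_f).
\]
This is a function of level $1$ on $X$ with $\|f\|\ll\|\psi\|$. Its integral is $w_0\int\psi$, where $w_0>0$ depends only on $Q$.

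\begin{lemma}\label{lem:unfold}
There is $w>0$, independent of the test functions, such that
\[
\int_{[\bH]}f(h)\varphi_1([hM])\varphi_2([hN])\,dh=w\sum_{x'\in P}\psi(x')\varphi_1([M_{x'}])\varphi_2([N_{x'}]).
\]
\end{lemma}

\begin{proof}
After unfolding, the left hand side is
\[
\sum_{\gamma\in\bG(\bQ)/\bH(\bQ)}\psi(\gamma x)\int_{\bH(\bA)}1_K(\gamma h_f)\varphi_1([hM])\varphi_2([hN])\,dh .
\]
The set of $h$ with $\gamma h_f\in K$ is non-empty exactly when $x'=\gamma x\in P$. It is then a coset of $\bH(\bR)\times(K\cap\bH(\bA_f))$, whose measure we call $w$. On this coset $\gamma h\Lambda=\Lambda$, so $\gamma$ maps $hM$ and $hN$ isometrically onto $M_{x'}$ and $N_{x'}$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed}}

We may assume that all test functions have norm at most $1$. Suppose that for all of them the integral in Lemma~\ref{lem:unfold} is $w_0$ times the expected value, up to an error $O(\varepsilon)$. Dividing by the same formula for constant functions, we see that the average over $P$ has the expected value up to $O(\varepsilon)$.

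For Theorem~\ref{thm:fixed} take $\varphi_1=1$. Lemma~\ref{lem:content} and Hermite's inequality give $R(N)\gg D\gg\min(q)$. So Theorem~\ref{thm:orbit} allows $\varepsilon=\min(q)^{-\kappa}$ for every packet, and Theorem~\ref{thm:fixed} follows.

For Theorem~\ref{thm:main} suppose first that $k\leq m$. The integral is
\[
\int_{[\bH_1]}\varphi_1([h_1M])\int_{[\bH_2]}f(h_2h_1)\varphi_2([h_2N])\,dh_2\,dh_1 .
\]
We apply Theorem~\ref{thm:orbit} to the lattice $h_1\Lambda$ in the inner integral, and then Proposition~\ref{prop:genus} in the outer one. This allows
\[
\varepsilon=R(M)^{-\kappa}+(\log2D)^AR(N)^{-\kappa}+\int_{[\bH_1]}\min(h_1M)^{-\kappa}\,dh_1 .
\]
The function $\rho=\min/\det^{1/k}$ on $\cS_k$ has a Lipschitz logarithm, and $\{\rho<\eta\}$ has measure $\ll\eta$. By Proposition~\ref{prop:genus}, the set of $h_1$ with $\min(h_1M)<D^{1/2k}$ therefore has measure $\ll D^{-1/2k}+R(M)^{-\kappa}$. As $R(M)\leq D$, the last integral is $\ll R(M)^{-\kappa}$.

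By Proposition~\ref{prop:rare} we need only consider packets with $R(M)\gg D_*^\delta$. If $k<m$ then $R(N)\gg D$. If $k=m$ then $k\geq3$, so $D_*=D$ and $R(N)\gg D^\delta$. In both cases $\varepsilon\ll D_*^{-\kappa}$, as required.

If $k>m$ we exchange the roles of $L$ and $L^\perp$ in the integral. It remains to see that $R(N_L)$ is rarely small. The lattice $L^\perp\cap\Lambda^\#$ is dual to the projection of $\Lambda$ to $L^\perp$, so it has determinant $D/\Delta$. Hence $L\mapsto L^\perp$ maps $\cH_D$ bijectively onto the set of $m$-dimensional subspaces of determinant $D'=\Delta^{m-1}D$ for the integral lattice $(\Lambda^\#,\Delta Q)$. We have $D'_*\asymp D_*$. Since $\Delta\Lambda^\#\subset\Lambda\subset\Lambda^\#$, the invariant $R$ of the lattice in $L^\perp$ changes only by a bounded factor. So Proposition~\ref{prop:rare} for $(\Lambda^\#,\Delta Q)$ gives what we need. \qed

\section{Equidistribution on Each Factor and Disjointness}\label{sec:single}

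In this section $m\geq3$. Let $Y=[\Spin(L^\perp)]$, with probability measure $\mu$. We denote the natural maps from $Y$ to $X$ and $Z$ by $y\mapsto x(y)$ and $y\mapsto z(y)$.

\subsection{The space of lattices}

The number $h(M)$ of classes in the genus of a positive definite integral lattice $M$ of fixed rank at least $2$ satisfies
\begin{equation}\label{classnumber}
h(M)\gg R(M)^{1/3}.
\end{equation}
In rank $2$ this follows from Siegel's bound and genus theory. In higher rank it follows from the mass formula \cite{CS}, whose cross terms have product at least $R(M)^{1/2}$.

\begin{theorem}[\cite{EMMV}]\label{thm:EMMV}
For every positive definite integral lattice $N$ of rank $m$ and every $\Phi$ of level $\mathfrak n$ on $Z$,
\[
\Bigl|\int_Y\Phi(z(y))\,d\mu-\int_Z\Phi\Bigr|\ll\mathfrak n^AR(N)^{-\kappa}\|\Phi\|.
\]
\end{theorem}

We explain how this formulation is obtained. A basis of $N$ and a real translation identify $Z$ with $[\SL_m]$, and $z(Y)$ with a maximal semisimple orbit whose real acting group is $\SO_m(\bR)$. For smooth $\Phi$ of compact support, \cite[Thm.~1.5]{EMMV} bounds the error by a negative power of the volume of the orbit times an adelic Sobolev norm. The classes in the spinor genus of $N$ give disjoint orbits of the stabilizer of $N$ in the acting group, with isotropy groups of bounded order. So the volume is $\gg$ the number of these classes, which is $\gg h(N)^\kappa\gg R(N)^\kappa$ by \cite[\S3]{EMMV} and \eqref{classnumber}.

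Given a Lipschitz function with $\|\Phi\|\leq1$, we smooth it at scale $\eta$ and cut it off smoothly at height $\eta^{-1}$. The result has Sobolev norm $\ll(\mathfrak n/\eta)^A$. The discarded region has Haar measure $\ll\eta^\kappa$. Testing against the cutoff function shows that it has $\mu$-measure $\ll\eta^\kappa+\eta^{-A}R(N)^{-\kappa}$. It remains to take for $\eta$ a small negative power of $R(N)$.

\subsection{The compact factor}

For $f$ on $X$ let $f^+(g)=\int_{[\Spin(V)]}f(g'g)\,dg'$. The following is \cite[Cor.~2.3]{ELMW}, which passes from $C^1$ functions to Lipschitz functions by uniform approximation.

\begin{theorem}[\cite{ELMW}]\label{thm:ELMW}
For $f$ of level $1$ on $X$,
\[
\Bigl|\int_Yf(x(y))\,d\mu-f^+(1)\Bigr|\ll\min(M)^{-\kappa}\|f\|.
\]
\end{theorem}

\subsection{Effective disjointness}

The next theorem is proved in Sections~\ref{sec:dynamics} and~\ref{sec:joint}. It requires no equidistribution on $X$.

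\begin{theorem}\label{thm:disjoint}
Let $1\leq k\leq m$ and $m\geq3$. Let $f$ and $\varphi$ be functions of level $1$ on $X$ and $Z$ with $\|f\|,\|\varphi\|\leq1$ and $\int_Z\varphi=0$. Then
\[
\Bigl|\int_Yf(x(y))\varphi(z(y))\,d\mu\Bigr|\ll(\log2D)^AR(N)^{-\kappa}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
The image of $\Spin(L^\perp)(\bA)$ is normal in $\bH_2(\bA)$, so every bounded continuous $\Psi$ on $[\bH_2]$ satisfies
\begin{equation}\label{spinorbits}
\int_{[\bH_2]}\Psi=\int_{[\bH_2]}\int_Y\Psi(yh)\,d\mu(y)\,dh .
\end{equation}
Let $\Psi(h)=f(h)\varphi([hN])$. The lattice $h\Lambda$ meets $L$ in $M$ and $L^\perp$ in $hN$. We apply Theorems~\ref{thm:ELMW} and~\ref{thm:disjoint} to this lattice, with the functions $f(\cdot\,h)$ and $\varphi-\int\varphi$. This shows that the inner integral is $f^+(h)\int\varphi$, up to the error in Theorem~\ref{thm:orbit}.

The function $f^+$ factors through the quotient of $X$ by the image of $\Spin(V)(\bA)$, which is a compact abelian group. Since $m\geq3$ and $Q$ is definite, $\bH_2(\bA)$ and $\bG(\bA)$ have the same image under the spinor norm. Hence $\bH_2(\bA)$ surjects onto this group, and $\int_{[\bH_2]}f^+=\int_Xf$.
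\end{proof}

In the same way, Theorem~\ref{thm:EMMV} and \eqref{spinorbits} give Proposition~\ref{prop:genus} in rank at least $3$.

\section{Quadratic Forms, Local Densities, and Contents}\label{sec:forms}

In this section $2\leq k\leq m$ and $m\geq3$. We prove Propositions~\ref{prop:rare} and~\ref{prop:counter}.

\subsection{Representation numbers}

Let $r(q)=|\mathcal R_q|$, and let $r_{\rm gen}(q)$ be the average of this number over the genus of $\Lambda$ with Siegel's weights. Clearly $r(q)\ll r_{\rm gen}(q)$. We call $q$ \emph{locally represented} if every $\Lambda_p$ represents it primitively. For such $q$, \cite[Thm.~2.1]{ELMW} states that
\begin{equation}\label{localglobal}
r(q)=r_{\rm gen}(q)\bigl(1+O(\min(q)^{-\kappa})\bigr).
\end{equation}

\begin{lemma}\label{lem:siegel}
If $q$ is locally represented and has determinant $D$, then for every $\varepsilon>0$
\[
D_*^{-\varepsilon}\ll_\varepsilon r_{\rm gen}(q)\,D^{-(m-1)/2}\ll_\varepsilon D_*^{\varepsilon}.
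\]
\end{lemma}

\begin{proof}
Siegel's formula \cite{Siegel} for primitive representations reads
\[
r_{\rm gen}(q)=C\,D^{(m-1)/2}\prod_p\alpha_p(q),
\]
with $C>0$ depending only on $Q$ and $k$. Here $\alpha_p$ is the density of the image of Haar measure on the primitive $n\times k$ matrices over $\bZ_p$ under the map $B\mapsto B^TQB$. This map is a submersion on a compact open set. So $\alpha_p$ is locally constant, takes finitely many values, and is positive on the image. In particular $\alpha_p(q)\asymp1$ for $p\mid2\Delta$.

For $p\nmid2\Delta$ the map is also a submersion modulo $p$. Hence $\alpha_p(q)=p^{-e}|\mathcal V(\bF_p)|$, where $\mathcal V$ is the variety of matrices $B$ of rank $k$ with $B^TQB=q$. It is smooth of pure dimension $e=nk-\frac12k(k+1)$, has bounded degree, and has an $\bF_p$-point. The geometric component through this point is defined over $\bF_p$, so $\alpha_p(q)\asymp1$ by the Lang--Weil estimate. If moreover $p\nmid D$, Witt's theorem identifies $\mathcal V(\bF_p)$ with a quotient of special orthogonal groups in $n$ and $m$ variables. As $m\geq3$, this gives $\alpha_p(q)=1+O(p^{-2})$.

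Thus $\prod_p\alpha_p(q)=\exp O(1+\omega(D))$, where $\omega$ counts prime divisors. Finally, $\omega(D)\leq\omega(D_*)+1$.
\end{proof}

\subsection{A genus of small content}

\begin{lemma}\label{lem:goodgenus}
If $\cH_D\neq\emptyset$, there is a locally represented form $q$ of determinant $D$ with $R(q)\gg D_*$.
\end{lemma}

\begin{proof}
Call a $\bZ_p$-lattice of rank $k$ \emph{admissible} if $\Lambda_p$ represents it primitively and its determinant is $D$ up to the square of a unit. Take $L\in\cH_D$ and let $W$ be $L$ as an abstract quadratic space. Each $W_p$ contains the admissible lattice $M_p$. If we replace finitely many of these by other admissible lattices in $W_p$, we obtain a locally represented lattice of determinant $D$. We choose the replacements so that their contents are small.

\emph{Step 1: primes $p\mid2\Delta$.} We find an admissible lattice of bounded content in $W_p$. If $v_p(D)$ is bounded we keep $M_p$, so assume that $v_p(D)$ is large. We identify $W_p$ with a member of a fixed finite list of subspaces of $V_p$, and make the following choices once for each member.

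Write $W_p=W'\perp\bQ_pw$ in such a way that the complement of $W'$ in $V_p$ is isotropic. This is automatic for $m\geq4$. For $m=3$ it excludes at most one square class for $Q(w)$, because an anisotropic quaternary space has square determinant, and $W_p$ represents at least two square classes. Let $e,e'$ be a hyperbolic pair orthogonal to $W'$. Extend a basis of $W'\cap\Lambda_p$ to a basis of $(W'\oplus\bQ_pe)\cap\Lambda_p$ by a vector $w'+\sigma e$ with $w'\in W'$.

For small $\tau$ replace this vector by $w'+\sigma(e+\tau e')$. We obtain a primitive sublattice of $\Lambda_p$ of determinant $2\tau\sigma^2\det(W'\cap\Lambda_p)$. As $v_p(D)$ is large, we can choose $\tau$ to make this equal to $D$. Then $2\tau$ is in the square class of $Q(w)$, so the sublattice spans a space isometric to $W_p$. Its content divides that of $W'\cap\Lambda_p$ and is therefore bounded.

\emph{Step 2: primes $p\nmid2\Delta$.} Here $\Lambda_p$ primitively represents every integral lattice of rank $k$ whose reduction has a radical of dimension $r\leq2$. Indeed, the non-degenerate part of the reduction embeds in $\Lambda/p\Lambda$. Its complement has dimension $m+r\geq2r+1$, and so contains a totally isotropic subspace of dimension $r$. The resulting embedding lifts by Hensel's lemma.

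If $p\nmid D$ we keep $M_p$. Let $p\mid D$, and let $W_p$ be any space of dimension $k$ and determinant $D$. Spaces of dimension at least $3$ represent units, so
\[
W_p\cong\langle u_1,\dots,u_{k-2},\beta_1,\beta_2\rangle
\]
with units $u_i$ and $v_p(\beta_i)\in\{0,1\}$. The sum $v_p(\beta_1)+v_p(\beta_2)$ has the parity of $v_p(D)\geq1$, and hence does not exceed it. Multiplying $\beta_2$ by an even power of $p$ therefore gives an admissible lattice. Its content is $1$ if $k\geq3$. The same holds if $k=2$ and $W_p$ represents a unit, which we then take as $\beta_1$. Otherwise the content is $p$, and $v_p(D)$ is even. This proves the lemma for $k\geq3$.

\emph{Step 3: binary forms.} Let $k=2$, and let $S$ be the set of primes $p\nmid2\Delta$ for which $W_p$ represents no unit. These primes are not split in $F=\bQ(\sqrt{-D})$. At a non-split prime there are two binary spaces of determinant $D$. They are exchanged by scaling with a non-norm from $F_p$, and one of them represents $1$.

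Let $S'$ be any finite set of non-split primes of even cardinality. There is a positive rational number that is a local non-norm exactly at $S'$ \cite[Ch.~III, Thm.~4]{Serre}. Scaling $W$ by it changes the isometry class of $W_p$ exactly for $p\in S'$, and almost all $M_p$ remain admissible. Take $S'\subset S$ with $|S\setminus S'|\leq1$. The content is now either bounded, or $\ll p$ for one prime with $p^2\mid D$. This proves the lemma unless $Q$ is the sum of squares and $|S|$ is odd.

\emph{Step 4: the sum of squares.} In this last case take $S'=S\cup\{p'\}$, where $p'$ ramifies in $F$ and is odd if possible. It suffices to show that both spaces at $p'$ contain an admissible lattice of content $1$. If $p'$ is odd then $v_{p'}(D)$ is odd, and this follows from Step~2.

Otherwise $p'=2$ and $F$ is $\bQ(\sqrt{-1})$ or $\bQ(\sqrt{-2})$. The lattices $\langle\beta,D/\beta\rangle$ with $\beta=3,5$ then span the two spaces. If $v_2(D)=2$, then $F=\bQ(\sqrt{-1})$ and we use $\beta=1$ in place of $5$. Over $\bZ_2$ we have
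\[
I_5\cong\langle3\rangle\perp(A_2\perp I_2)\cong\langle5\rangle\perp(\langle5\rangle\perp I_3)\cong\langle1\rangle\perp I_4 .
\]
Now $A_2$ primitively represents all $\tau\equiv2\pmod4$, $I_2$ all $\tau\equiv1\pmod4$, and $I_3$ all $\tau\equiv1,2,3,5,6\pmod8$. Hence $A_2\perp I_2$ primitively represents every $\tau\in\bZ_2$, the lattice $\langle5\rangle\perp I_3$ every $\tau\not\equiv4\pmod8$, and $I_4$ every $\tau\equiv4\pmod8$. So the two lattices are admissible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rare}}

We may assume that $D_*$ is large. Each class $q$ of determinant $D$ accounts for $r(q)/|\mathrm O(q)|\asymp r(q)$ elements of $\cH_D$.

Consider the genus from Lemma~\ref{lem:goodgenus}. The measure in Proposition~\ref{prop:genus} gives comparable weights to its classes. By that proposition and \eqref{classnumber}, $\gg D_*^{1/3}$ of them have their shape in a fixed compact set, and these satisfy $\min(q)\gg D^{1/k}$. Now \eqref{localglobal} and Lemma~\ref{lem:siegel} give
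\[
|\cH_D|\gg_\varepsilon D^{(m-1)/2}D_*^{1/3-\varepsilon}.
\]
On the other hand, a class $q$ of determinant $D$ is determined by the class of $q/c(q)$. If $R(q)\leq D_*^\delta$, the latter has a reduced Gram matrix with entries $\ll D_*^\delta$. So there are $\ll D_*^{1/10}$ such classes. By Lemma~\ref{lem:siegel} they account for $\ll_\varepsilon D^{(m-1)/2}D_*^{1/10+\varepsilon}$ subspaces. Since $\frac13-\frac1{10}>\frac15$, the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop:counter}}

The form $Q$ takes no value congruent to $1$ modulo $4$. Let $L\in\cH_{p^2}$. A binary lattice with only even values has determinant $0$ or $3$ modulo $4$, so $M_L$ has a vector of odd value.

Suppose that $p\nmid c(M_L)$. Then $M_L$ has a primitive vector whose value $a$ is prime to $2p$. Completing it to a basis gives an equation $ac-b^2=p^2$. So $-1$ is a square modulo $a$, and $a\equiv1\pmod4$, which is impossible. Hence the Gram matrix of $M_L$ is $p$ times a unimodular matrix, and $M_L\cong pI_2$.

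It remains to see that $pI_2$ is represented. At primes greater than $3$ it is primitively represented by Step~2 above. At $3$ it embeds in the unimodular lattice $\langle8,8,8\rangle$. At $2$ it is isometric to $\langle3,3\rangle$, because $p/3\equiv1\pmod4$ is a sum of two squares in $\bZ_2$. So $r(pI_2)>0$ for large $p$ by \eqref{localglobal}. \qed

\section{Generic Points and Their Displacements}\label{sec:dynamics}

From now on we work under the hypotheses of Theorem~\ref{thm:disjoint}, and we write $R=R(N)$.

\subsection{The auxiliary prime}

Let $p_0>n$ be a large constant depending on $Q$. By Chebyshev's estimate there is a prime
\[
p\nmid\Delta D,\qquad p_0\leq p\ll\log2D .
\]
By Lemma~\ref{lem:content}, $\Lambda_p=M_p\perp N_p$ and all three lattices are unimodular. Put $t=p^2$, and let $\tK=\Spin(N_p)$ be the hyperspecial subgroup defined by $N_p$. We write $K_p[i]$, $K'_p[i]$ and $\tK[i]$ for the subgroups that act trivially modulo $t^i$. For endomorphisms, $\|\cdot\|$ is the operator norm with respect to $N_p$ or $\Lambda_p$.

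As $m\geq3$, the lattice $N_p$ contains a hyperbolic pair $e,e'$. Let $s(\lambda)$ multiply $e$ by $\lambda^2$, multiply $e'$ by $\lambda^{-2}$, and fix their orthogonal complement. This cocharacter lifts to the spin group, and $s(\bZ_p^\times)\subset\tK$. We put $a=s(p)$.

An endomorphism $w$ has \emph{weight} $r$ if $s(\lambda)ws(\lambda)^{-1}=\lambda^{2r}w$. In that case $\|a^{-j}wa^j\|=t^{rj}\|w\|$. The weights range from $-2$ to $2$, and the norm of an endomorphism is the largest norm of its weight components. Endomorphisms of weight $\pm2$ are self-adjoint. So skew-adjoint endomorphisms involve only the weights $0$ and $\pm1$.

\subsection{Growth of displacements}

We decompose $g\in K'_p[1]$ as $g=1+w_0+w_-+w_+$, where $w_0$ is a scalar, $w_-$ is skew-adjoint, and $w_+$ is self-adjoint of trace zero. The last two range over spaces of dimensions
\[
d_-=\tfrac12m(m-1),\qquad d_+=\tfrac12(m^2+m-2).
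\]
For $j\geq0$ and $b\in\tK$ put
\[
\nu_j(g)=\max\bigl(t^j\|w_-\|,\,t^{2j}\|w_+\|\bigr),\qquad g^{b,j}=(ba^j)^{-1}g(ba^j).
\]

\begin{lemma}\label{lem:shear}
Let $g\in K'_p[1]$.
\begin{enumerate}
\item $\max_{b\in\tK}\|g^{b,j}-1-w_0\|=\nu_j(g)$.
\item If $b\in b_0\tK[i]$ then $\|g^{b,j}-g^{b_0,j}\|\leq t^{-i}\nu_j(g)$.
\item The components of $g^{b,j}-1$ of weight at most $0$ have norm at most $\|g-1\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound in (1) and claim (3) follow from the description of the weights. So does (2), because $b^{-1}w_\pm b-b_0^{-1}w_\pm b_0$ is of the same type as $w_\pm$ and has norm at most $t^{-i}\|w_\pm\|$.

As $p$ is odd, the norm of an endomorphism is the larger of the norms of its skew-adjoint and self-adjoint parts. It therefore remains to show the following. If $w=w_-$ or $w=w_+$ has norm $1$, then for some $b$ the component of $b^{-1}wb$ of weight $1$, respectively $2$, has norm $1$.

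Suppose not, reduce modulo $p$, and put $v=be'$. In the skew-adjoint case $wv\in\bF_pv$, and in the self-adjoint case $\langle wv,v\rangle=0$. By Hensel's lemma and Lang's theorem, $\tK$ is transitive on the isotropic lines modulo $p$. So these identities hold for all isotropic $v\in\bF_p^m$. The isotropic cone is absolutely irreducible and $p$ is large, so by the Lang--Weil estimate they hold on the whole cone. In the first case the cone lies in one eigenspace of $w$. In the second case $\langle wv,v\rangle$ is a multiple of the quadratic form. Either way $w$ is a scalar modulo $p$. It has trace zero, so it vanishes modulo $p$, a contradiction.
\end{proof}

We now compare the sets of displacements that stay small in the two factors.

\begin{lemma}\label{lem:count}
Let $J\geq\ell\geq1$.
\begin{enumerate}
\item The group $U=K_p[J]\SO(M_p)$ has index $\ll t^{J(d_-+km)}$ in $K_p$, and $(ba^j)^{-1}U(ba^j)\subset K_p$ for all $b\in\tK$ and $0\leq j\leq J$.
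\item The set $\Omega=\{g\in K'_p[1]:\nu_J(g)<t^\ell\}$ is a union of cosets of $K'_p[2J]$. Its relative measure in $K'_p$ is $\ll t^{m^2\ell-J(d_-+2d_+)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The reductions of $K_p$ and $\SO(M_p)$ modulo $t^J$ have orders $\asymp t^{J\dim\SO_n}$ and $\asymp t^{J\dim\SO_k}$, and $\dim\SO_n-\dim\SO_k=d_-+km$. This gives the index. The group $\SO(M_p)$ commutes with $ba^j$. If $1+w\in K_p[J]$, orthogonality gives $w+w^*=-w^*w$. So the skew-adjoint part of $w$ has norm at most $t^{-J}$, and its self-adjoint part has norm at most $t^{-2J}$. Both remain integral after conjugation by $ba^j$.

(2) The first claim is clear. For $g\in K'_p[1]$ and $c\in t\bZ_p$ we have $\det(g+c)=1+cu$ with a unit $u\equiv m\pmod p$. Hence $g$ is determined modulo $t^{2J}$ by $w_-$ and $w_+$. For $g\in\Omega$ these take at most $t^{(J+\ell)d_-}$ and $t^{\ell d_+}$ values modulo $t^{2J}$. Since $K'_p[2J]$ has index $\asymp t^{2J(d_-+d_+)}$, the claim follows.
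\end{proof}

The hypothesis $k\leq m$ enters only through the inequality
\begin{equation}\label{gap}
2d_+-km=m(m-k)+m-2\geq1 .
\end{equation}

\subsection{The parameters}

We will choose integers $3\leq C_1<C_2<C_3$ in this order, depending only on $n$, and after them the constant $p_0$. Let $\ell\geq0$ be the largest integer with $t^{C_3\ell}\leq R$. We will prove that
\begin{equation}\label{goal}
\Bigl|\int_Yf(x(y))\varphi(z(y))\,d\mu\Bigr|\ll t^{-\kappa\ell}.
\end{equation}
This implies Theorem~\ref{thm:disjoint}, because $t^{-\ell}<tR^{-1/C_3}$ and $t\ll(\log2D)^2$.

We may assume that $\ell\geq1$. Then $t^\ell\geq p_0^2$ exceeds any given implicit constant. Put
\[
i=m(\ell+2),\qquad j_0=C_1\ell,\qquad J=C_2\ell .
\]
In the proof of \eqref{goal}, the exponents $A$ and $\kappa$ do not depend on $C_1,C_2,C_3$.

\subsection{Mixing and generic points}

Groups act on functions by $(g.F)(y)=F(yg)$. We use property $(\tau)$ in its uniform form, see \cite{Clozel} and \cite[Thm.~4.1 and (4.1)]{EMMV}. It implies that if $F,F'\in L^2(Y)$ have mean zero and are invariant under $\tK[i]$, then
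\begin{equation}\label{tau}
|\langle a^j.F,F'\rangle|\ll[\tK:\tK[i]]\;t^{-\kappa j}\|F\|_2\|F'\|_2,
\end{equation}
uniformly in $N$ and $p$. For $m=4$ one applies property $(\tau)$ to each simple factor, using that $s$ projects non-trivially to all of them.

Let $\Av_jF(y)$ be the average of $F(yba^j)$ over $b\in\tK[i]$. Suppose that $F$ is invariant under $\tK[i]$ and $|F|\leq1$. Applying \eqref{tau} to $F-\mu(F)$ and $\Av_jF-\mu(F)$ gives
\begin{equation}\label{meanergodic}
\|\Av_jF-\mu(F)\|_2\ll t^{A\ell-\kappa j}.
\end{equation}

For $u\in\bG'(\bQ_p)$ with $\|u\|\leq t^{\ell+2}$ we define
\[
F_u(y)=f(x(y))\,\varphi(z(y)u).
\]
The integral in \eqref{goal} is $\mu(F_1)$. We have $\|u^{-1}\|\leq t^{(m-1)(\ell+2)}$, so $F_u$ is invariant under $\tK[i]$. Moreover $F_u$ depends only on the coset $uK'_p$, and there are at most $t^{A\ell}$ such cosets.

We call $y\in Y$ \emph{generic} if
\[
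|\Av_jF_u(yb_0)-\mu(F_u)|\leq t^{-\ell}
\]
for all these $u$, all $b_0\in\tK$ and all $j\geq j_0$. Only the coset $b_0\tK[i]$ matters here. By \eqref{meanergodic} and Chebyshev's inequality, the set of non-generic points has measure $\ll t^{A\ell-\kappa j_0}$. We fix $C_1$ so large that this is $\ll t^{-\ell}$. Then the generic points have measure at least $\frac34$.

\subsection{A pair that separates in only one factor}

\begin{proposition}\label{prop:pair}
For suitable $C_2$ and all large $C_3$, there are generic points $y_1,y_2$ and elements $g\in\bG(\bR)K$, $g'\in\bG'(\bR)K'$ such that
\begin{itemize}
\item $x(y_2)=x(y_1)g$ and $z(y_2)=z(y_1)g'$,
\item $g_\infty$ and $g'_\infty$ have distance at most $2t^{-\ell}$ from the identity,
\item $g_p\in U$, $g'_p\in K'_p[2j_0]$ and $\nu_J(g'_p)\geq t^\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $B\subset\bG(\bR)$ and $B'\subset\bG'(\bR)$ be the balls of radius $t^{-\ell}$ around the identity. Let $K^p$ and $K'^p$ be the parts of $K$ and $K'$ away from $p$.

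The space $X$ is a finite union of orbits of $\bG(\bR)K$. By Lemma~\ref{lem:count}(1) it is covered by $\ll t^{A\ell+J(d_-+km)}$ sets of the form $x(B\times U\times K^p)$. By Theorem~\ref{thm:EMMV} there is a fixed compact subset of $\cS_m$ whose preimage $Z_0\subset Z$ satisfies $\mu(z^{-1}Z_0)\geq\frac34$. As $\SL_m$ has class number one, $Z_0$ is covered by $\ll t^{Aj_0}$ sets of the form $z(B'\times K'_p[2j_0]\times K'^p)$. Hence there is a set $E$ of generic points with
\begin{equation}\label{lower}
\mu(E)\gg t^{-Aj_0-J(d_-+km)}
\end{equation}
such that $x(E)$ and $z(E)$ each lie in one member of the respective cover.

Fix $y_1\in E$. Every $y_2\in E$ has displacements $g,g'$ that satisfy all the conditions, except possibly the bound on $\nu_J$. Suppose that this bound always fails. Then $z(E)$ is contained in
\[
z(y_1)(B'B'\times\Omega\times K'^p).
\]
Let $d(z)$ be the distance from $z$ to this set along the orbit of $\bG'(\bR)$, and let $\Phi=\max(0,1-d)$. This function has level $t^{2J}$ and norm at most $2$. Its support lies in the image of the product of a fixed real ball with $\Omega\times K'^p$. So Theorem~\ref{thm:EMMV} and Lemma~\ref{lem:count}(2) give
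\begin{equation}\label{upper}
\mu(E)\leq\int_Y\Phi(z(y))\,d\mu\ll t^{m^2\ell-J(d_-+2d_+)}+t^{AJ}R^{-\kappa}.
\end{equation}
If $C_3$ is large in terms of $C_2$, the second term is smaller than the first. Then \eqref{lower}, \eqref{upper} and \eqref{gap} give $t^J\ll t^{Aj_0}$. This is a contradiction once $C_2\geq AC_1+1$ and $p_0$ is large.
\end{proof}

\section{Proof of Effective Disjointness}\label{sec:joint}

\subsection{Almost invariance in the second factor}

\begin{proposition}\label{prop:invariance}
There is $v=1+\xi_1+\xi_2\in\bG'(\bQ_p)$, where $\xi_r$ has weight $r$, such that $t^\ell\leq\|v\|\leq t^{\ell+2}$ and
\[
|\mu(F_1)-\mu(F_v)|\ll t^{-\ell}.
\]
\end{proposition}

\begin{proof}
Take $y_1,y_2,g,g'$ from Proposition~\ref{prop:pair}. Let $j\leq J$ be minimal with $\nu_j(g'_p)\geq t^\ell$. Since $\nu_j(g'_p)\leq t^{2j-2j_0}$ we have $j>j_0$, and minimality gives $\nu_j(g'_p)\leq t^{\ell+2}$. By Lemma~\ref{lem:shear}(1) there is $b_0\in\tK$ such that $u=(g'_p)^{b_0,j}$ satisfies $t^\ell\leq\|u\|\leq t^{\ell+2}$.

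Let $b\in b_0\tK[i]$. Lemma~\ref{lem:shear}(2) gives
\[
\|u^{-1}(g'_p)^{b,j}-1\|\leq t^{(m-1)(\ell+2)}\,t^{-i}\,t^{\ell+2}=1 .
\]
So the displacement at $p$ between $z(y_1ba^j)$ and $z(y_2ba^j)$ lies in $uK'_p$. By Lemma~\ref{lem:count}(1), the displacement at $p$ between $x(y_1ba^j)$ and $x(y_2ba^j)$ lies in $K_p$. The displacements at all other places are unchanged. As $f$ and $\varphi$ have level $1$ and norm at most $1$, we get
\[
F_1(y_2ba^j)=F_u(y_1ba^j)+O(t^{-\ell}).
\]
We average over $b\in b_0\tK[i]$ and use that both points are generic. This gives $\mu(F_1)=\mu(F_u)+O(t^{-\ell})$.

Let $\xi_1,\xi_2$ be the components of $u$ of weights $1$ and $2$, and put $v=1+\xi_1+\xi_2$. This element is unipotent, with inverse $1-\xi_1-\xi_2+\xi_1^2$ of norm at most $t^{2\ell+4}$. By Lemma~\ref{lem:shear}(3) we have $\|u-v\|\leq t^{-2j_0}\leq t^{-2\ell-4}$. Hence $\|v\|=\|u\|$ and $u\in vK'_p$, so $F_u=F_v$.
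\end{proof}

\subsection{Proof of Theorem~\ref{thm:disjoint}}

To prove \eqref{goal} it remains to bound $\mu(F_v)$. Define
\[
\Phi(z)=\int_{\bZ_p^\times}\varphi(zs(\lambda)v)\,d\lambda,
\]
where $d\lambda$ is the Haar probability measure. Both $\mu$ and $f$ are invariant under $s(\bZ_p^\times)$, so $\mu(F_v)=\int_Yf(x(y))\Phi(z(y))\,d\mu$. The function $\Phi^2$ has level $t^i$ and bounded norm. By the Cauchy--Schwarz inequality and Theorem~\ref{thm:EMMV},
\begin{equation}\label{CS}
\mu(F_v)^2\leq\int_Y\Phi(z(y))^2\,d\mu=\int_Z\Phi^2+O(t^{A\ell}R^{-\kappa}).
\end{equation}
The error term is $O(t^{-\ell})$ if $C_3$ is large.

Since $\varphi$ is invariant under $s(\bZ_p^\times)$, we have $\int_Z\Phi^2=\int\langle v_\lambda.\varphi,\varphi\rangle\,d\lambda$, where
\[
v_\lambda=v^{-1}s(\lambda)vs(\lambda)^{-1}=1+(\lambda^2-1)\xi_1+(\lambda^2-1)\bigl((\lambda^2+1)\xi_2-\xi_1^2\bigr).
\]
Outside a set of measure $\ll t^{-\ell/6}$, both $|\lambda^2-1|_p$ and $|\lambda^2+1|_p$ are at least $t^{-\ell/6}$. We claim that $\|v_\lambda\|\geq t^{\ell/6}$ for such $\lambda$. If $\|\xi_1\|\geq t^{\ell/3}$, this follows from the component of weight $1$. Otherwise $\|\xi_2\|\geq t^\ell$, so that $\|(\lambda^2+1)\xi_2\|\geq t^{5\ell/6}>\|\xi_1^2\|$. Then the component of weight $2$ has norm at least $t^{2\ell/3}$.

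By strong approximation, the only $\bG'(\bQ_p)$-invariant functions in $L^2(Z)$ are the constants. As $m\geq3$, Oh's bound \cite[Thm.~1.1]{Oh} applies to the $K'_p$-invariant function $\varphi$ of mean zero. It gives $|\langle g.\varphi,\varphi\rangle|\ll\|g\|^{-\kappa}$ for all $g\in\bG'(\bQ_p)$, uniformly in $p$. Therefore $\int_Z\Phi^2\ll t^{-\kappa\ell}$. Together with \eqref{CS} and Proposition~\ref{prop:invariance} this proves \eqref{goal}, and hence Theorem~\ref{thm:disjoint}. \qed

\appendix

\section{Duke's Theorem for a Single Genus}\label{app:duke}

For $k=2$, Proposition~\ref{prop:genus} is a known variant of Duke's theorem \cite{Duke}. It is usually stated for fundamental discriminants, so we recall how the general case follows from the literature.

Up to scaling, $M$ is a proper ideal of the order $\mathcal O_c$ of conductor $c$ in an imaginary quadratic field of discriminant $d$, and $|d|c^2\asymp R(M)$. The genus of $M$ is a coset of the squares in $\operatorname{Pic}(\mathcal O_c)$, and the squares have index $\ll_\varepsilon R(M)^\varepsilon$. We smooth the test function as in Section~\ref{sec:single} and use the spectral decomposition of the modular surface. It then suffices to show that
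\[
W_c=\frac1{|\operatorname{Pic}(\mathcal O_c)|}\sum_{\mathfrak a\in\operatorname{Pic}(\mathcal O_c)}\chi(\mathfrak a)u(z_{\mathfrak a})\ll(1+|t_u|)^A(|d|c^2)^{-\kappa}.
\]
Here $z_{\mathfrak a}$ is the CM point of $\mathfrak a$, the character $\chi$ has order at most $2$, and $u$ is an $L^2$-normalized Hecke--Maass cusp form or a unitary Eisenstein series with spectral parameter $t_u$.

Let $c_0\mid c$ be the conductor of $\chi$. We use Waldspurger's formula in the explicit form of \cite{CST}, or Hecke's formula for Eisenstein series. Together with Siegel's bound it gives
\[
|W_{c_0}|^2\ll_\varepsilon(1+|t_u|)^A(|d|c_0^2)^{-1/2+\varepsilon}\,\bigl|L(\tfrac12,u\otimes\chi_1)L(\tfrac12,u\otimes\chi_2)\bigr|,
\]
where $\chi_1,\chi_2$ are real Dirichlet characters whose conductors have product $|d|c_0^2$. The subconvex bound \cite[Thm.~1.1]{MV} now gives the required estimate for $c=c_0$. The Hecke relations between CM points of different conductors, used as in \cite{CU}, together with the Kim--Sarnak bound, give
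\[
|W_c|\ll_\varepsilon(c/c_0)^{-1/2+7/64+\varepsilon}\,|W_{c_0}|.
\]
This yields the general case.

\end{document}
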